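# Invariance of white noise for the modified KdV equation on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that white noise on the circle is invariant under the renormalized real mKdV equation, both focusing and defocusing. Almost surely, the classical solutions with mollified white-noise data converge for all times, and the limit does not depend on the mollifier. This settles the mKdV case of a problem of Oh, Quastel and Valkó. The convergence follows from a deterministic global theorem in a space that contains white noise.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. All data have mean zero. We consider real solutions of

$$u_t+u_{xxx}=6\sigma(u^2-\mu)u_x,\qquad \mu=\int_{\mathbb T}u^2,\qquad \sigma=\pm1. \tag{1}$$

If $u$ solves (1), then $u(x+6\sigma\mu t,t)$ solves the usual mKdV equation. Write $S_t$ for the global flow of (1) on smooth data.

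White noise of variance $\varsigma>0$ is $\xi=\sqrt\varsigma\sum_{n\ne0}g_ne^{2\pi inx}$, where $g_1,g_2,\dots$ are independent standard complex Gaussians and $g_{-n}=\bar g_n$. Conservation of $\mu$ suggests that its law is invariant. However, $\xi\in H^s$ only for $s$ below the scaling-critical exponent $-1/2$.

### Previous results

Let $\mathcal FL^{s,r}$ have the norm $\|\langle n\rangle^s\hat u(n)\|_{\ell^r}$.

- The equation is globally well-posed in $L^2$, by Kappeler–Topalov [KT] in the defocusing case and Forlano [F] for both signs.
- Nguyen [N] used Christ's power series method [C] to solve (1) locally in $\mathcal FL^{s,r}$ for $s\ge1/2$ and $r'(s+1/4)>1$. Chapouto [Ch] reached all $r<\infty$, still with $s\geq 1/2$.
- Kappeler–Molnar [KM] treated $\mathcal FL^{0,r}$, $2<r<\infty$. They proved local well-posedness in the defocusing case and small-data global well-posedness for both signs.

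White noise lies outside all these spaces.

Bourgain [B] proved invariance of the much smoother Gibbs measures. Oh, Quastel and Valkó [OQV] showed that white noise is a weak limit of such measures, a property they called *formal invariance*. They left open actual invariance, which they describe as holding regardless of how the data are regularized [OQV, §1.4].

Invariance of white noise is known for KdV [QV] and for the fourth-order NLS [OTW]. A recent preprint of Deya [D] treats the defocusing cubic NLS through its Galerkin approximations. To my knowledge, no white-noise dynamics for mKdV has been constructed, even locally in time.

### New results

**Theorem 1.** Let $\sigma=\pm1$ and $\varsigma>0$. There is a measurable map $\xi\mapsto(\Phi_t\xi)_{t\in\mathbb R}$ with the following properties.

1. Almost surely, $S_t(\varrho_j*\xi)\to\Phi_t\xi$ in $C([-t_*,t_*];H^s)$ for all $t_*<\infty$ and $s<-1/2$. This holds simultaneously for all sequences of smooth real kernels that are bounded in $L^1(\mathbb T)$ and satisfy $\hat\varrho_j(n)\to1$ for each $n$. It also holds for sharp Fourier truncations of $\xi$.
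2. For every $t$, $\Phi_t\xi$ has the law of $\xi$.
3. For all $t,t'$, almost surely $\Phi_{t'}\Phi_t\xi=\Phi_{t+t'}\xi$.

Let $\theta$ denote the mean-zero primitive of $u$. For continuous $\theta$, define the localized Fourier–Lebesgue norm

$$\|u\|_{X^{\alpha,\gamma}}=\sup_{0<|I|\le1}\ \sup_{\tau\in\mathbb R}\ |I|^{-\gamma}\langle\tau\rangle^{-\alpha}\Big|\int_Ie^{-i\tau x}\,d\theta(x)\Big|,$$

where $I$ ranges over intervals and the integral is defined by parts.

**Theorem 2.** Let $\sigma=\pm1$, $0<\gamma<1$, $0\le\alpha<\gamma^2/10$ and $s<-\frac12-4\alpha/\gamma^2$. The flow $S_t$ has a unique extension $\Phi:X^{\alpha,\gamma}\to C(\mathbb R;H^s)$ with the following property. If $u_j$ is bounded in $X^{\alpha,\gamma}$ and $u_j\to u$ in distributions, then $\Phi u_j\to\Phi u$ in $C([-t_*,t_*];H^s)$ for every $t_*$.

Hölder's inequality gives $\mathcal FL^{-\alpha,r}\subset X^{\alpha,1/r-\alpha}$ for $1<r<\infty$ and $0\le\alpha<1/r$. So Theorem 2 also covers arbitrarily large data in each of these spaces $\mathcal FL^{0,r}$, and in $H^{-1/50}$.

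As in [KT, KM], solutions are defined as unique limits of classical solutions. We do not claim unconditional uniqueness, or that every solution stays in $X^{\alpha,\gamma}$.

### Method

The idea of [C, N] is to expand a solution in multilinear operators indexed by trees, and to bound every tree by iterating one Hölder estimate in Fourier–Lebesgue norms. For the time evolution (1), the resonant term stops this method at $s=1/2$.

We apply the method instead to the Riccati equation of the Lax operator (§3). Fourier–Lebesgue norms are invariant under frequency shifts, so the series converges down to distance $\langle\lambda\rangle^\eta$ from the real axis, with $\eta$ small. This gives a conserved bound. That bound yields compactness (§4) and determines the growth of the time-evolution matrix up to a factor $e^{o(|\lambda|)}$ (§5). A Phragmén–Lindelöf argument then shows that limits are unique (§6).

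Several other ideas have precedents:

- Series for conserved spectral quantities appear in [KoT, KVZ].
- The quasimomentum is used to study the frequencies of (1) in [KM].
- For flows viewed as entire matrix cocycles, see [HO].
- Lemma 6 is in the spirit of Benedicks [Bd].
- Section 6 is in the spirit of Bennewitz's proof of the Borg–Marchenko theorem [Bn]. A Liouville principle also appears in [D].

## 2. The Lax pair

In §§2–6 we replace $u$ by $iu$ if $\sigma=-1$. Thus $u$ is a smooth solution of (1) with $\sigma=1$, and is either real (the *real case*) or purely imaginary (the *imaginary case*).

The equation is equivalent to $U_t-V_x+[U,V]=0$, where

$$U=\begin{pmatrix}u&\lambda\\-\lambda&-u\end{pmatrix},\qquad V=(4\lambda^2+2u^2-6\mu)U+\begin{pmatrix}-u_{xx}&2\lambda u_x\\2\lambda u_x&u_{xx}\end{pmatrix}.$$

We use two other forms of $\Psi'=U\Psi$. With $\Psi=(f,-ig)$ and $k=-i\lambda$, it reads

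$$f'=uf+kg,\qquad g'=kf-ug. \tag{2}$$

With $Y=e^{-\theta\sigma_3}\Psi$ and $\sigma_3=\operatorname{diag}(1,-1)$, it reads

$$Y'=\lambda\begin{pmatrix}0&e^{-2\theta}\\-e^{2\theta}&0\end{pmatrix}Y. \tag{3}$$

Let $T(x,y;\lambda)$ be the transfer matrix of (3) from $y$ to $x$. Set $M(x)=T(x+1,x)$ and $\Delta=\frac12\operatorname{tr}M$. Let $F(x;\lambda)$ be the transfer matrix of $\Psi_t=V\Psi$ from time $0$ to time $t$, written in the variable $Y$. It is periodic in $x$, and

$$T^t(x,y)F(y)=F(x)T^0(x,y), \tag{4}$$

where superscripts indicate time. In particular, $\Delta$ is conserved.

The matrices $T$ and $F$ are entire in $\lambda$ with determinant one. Replacing $\lambda$ by $-\lambda$ conjugates them by $\sigma_3$. For real $\lambda$ they lie in $SL_2(\mathbb R)$ in the real case and in $SU(2)$ in the imaginary case.

Let $L(\lambda)\ge0$ be the logarithm of the spectral radius of $M$. It is continuous and subharmonic. Put

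$$E=\{\lambda\in\mathbb R:L(\lambda)=0\},\qquad L^*=\max(L,|\operatorname{Im}\lambda|).$$

In the imaginary case, $E=\mathbb R$ and $L\le|\operatorname{Im}\lambda|$ by Gronwall's inequality. In the real case,

$$\big(\operatorname{Im}Y_1\bar Y_2\big)'=\operatorname{Im}\lambda\,\big(e^{2\theta}|Y_1|^2+e^{-2\theta}|Y_2|^2\big), \tag{5}$$

so $L$ is positive and harmonic off $E$. Since $L(i\kappa)/\kappa\to1$, it follows that $L\ge|\operatorname{Im}\lambda|$ in that case.

In both cases, $L^*$ is harmonic off $E$ and vanishes on $E$. By Floquet theory, $E$ is a locally finite union of nondegenerate closed intervals.

### An invariant class

Fix $0<\eta<1/8$ and $A\ge2$. Put

$$\beta=\tfrac12+3\eta<1,\qquad h(\lambda)=A\langle\lambda\rangle^\eta,\qquad\Omega=\{\operatorname{Im}\lambda>h(\lambda)\}.$$

Let $\mathcal B_A$ be the set of smooth mean-zero potentials for which $\Delta=\cos p$ on $\Omega$, where $p$ is holomorphic, is purely imaginary on the imaginary axis, and satisfies

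$$|p(\lambda)-\lambda|\le h(\lambda)/2. \tag{6}$$

Such a $p$ is unique, and $L=\operatorname{Im}p$ on $\Omega$. The set $\mathcal B_A$ is invariant under $S_t$ and increases with $A$.

For $u\in\mathcal B_A$, implicit constants depend only on $A$ and $\eta$. Constants with a subscript $u$ may also depend on the smooth solution and on $t$. For example, $\log\|F\|\le C_u\langle\lambda\rangle^3$.

We have

$$L^*(\lambda)\le|\operatorname{Im}\lambda|+C\langle\lambda\rangle^\eta\quad\text{on }\mathbb C. \tag{7}$$

Only the real case needs proof. There $\Delta$ is even, of exponential type, and has only real zeros. Hence $|\Delta(a+ib)|$ increases with $|b|$, and (7) follows from (6).

For a large $\rho_0=\rho_0(A,\eta)$, let

$$\mathcal S=\{|\lambda|\ge\rho_0,\ |\operatorname{Im}\lambda|\ge|\lambda|/4\},$$

and let $\mathcal S_+\subset\Omega$ be its upper half. The two sectors omitted from $\mathcal S$ have opening less than $\pi/3$. So the Phragmén–Lindelöf principle applies in them to subharmonic functions of at most cubic growth.

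On $\Omega$, let $\Pi_\pm$ be the eigenprojections of $M^0(x)$ for the eigenvalues $e^{\mp ip}$. Then

$$\log\|F\Pi_\pm\|=\pm4t\operatorname{Im}p^3+O_u(1)\quad\text{on }\mathcal S_+. \tag{8}$$

To see this, note that the slopes $m_\pm=\Psi_2/\Psi_1$ of the Floquet solutions solve $m'=-\lambda-2um-\lambda m^2$. They have the standard expansions

$$m_\pm=\mp i\Big(1-\frac{u^2+u_x}{2\lambda^2}\Big)-\frac u\lambda+O_u(|\lambda|^{-3}).$$

These are justified by solving for the remainder by contraction, since $(\partial_x\mp2i\lambda)^{-1}=O(|\lambda|^{-1})$ on $C(\mathbb T)$. Integrating $u+\lambda m_+$ over a period gives $p=\lambda-\mu/(2\lambda)+O_u(|\lambda|^{-2})$. Therefore

$$\partial_t\log\Psi_1=V_{11}+V_{12}m_\pm=\mp i(4\lambda^3-6\mu\lambda)+O_u(1)=\mp4ip^3+O_u(1),$$

which proves (8). This is where the renormalization in (1) is used.

## 3. The tree expansion

**Proposition 3.** Suppose $0\le\alpha<\gamma<1$ and $\eta>\alpha/(\gamma(\gamma-\alpha))$. For every $R$ there is an $A$ such that all smooth $u$ with $\|u\|_{X^{\alpha,\gamma}}\le R$ belong to $\mathcal B_A$.

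*Proof.* In this proof, constants may depend on $R,\alpha,\gamma,\eta$ but not on $A$. Choose $2\le r<\infty$ with $(\alpha+1/r)/\gamma\le\eta(\gamma-\alpha)$. Fix $\lambda\in\Omega$ and write $h=h(\lambda)$ and $\Lambda=\langle\lambda\rangle^{1/\gamma}$.

**The Riccati equation.** Let $\varphi$ be a real Schwartz function with $\int\varphi=1$ and $\hat\varphi$ supported in $[-1,1]$. Put $\varphi_\Lambda=\Lambda\varphi(\Lambda\,\cdot)$, $u_{\rm lo}=\varphi_\Lambda*u$ and $\theta_{\rm hi}=\theta-\varphi_\Lambda*\theta$. Since $\|\theta\|_{C^\gamma}\lesssim1$, we have $\|\theta_{\rm hi}\|_\infty\lesssim\langle\lambda\rangle^{-1}$.

In (2), substitute $f=e^{\theta_{\rm hi}}\psi(1+m)$ and $g=e^{-\theta_{\rm hi}}\psi(1-m)$. We obtain a solution provided that

$$m'+2km=c_0+c_1m+c_2m^2,\qquad \psi'/\psi=k-\tfrac12c_1-c_2m, \tag{9}$$

where

$$c_0=u_{\rm lo}-k\sinh2\theta_{\rm hi},\quad c_1=-2k(\cosh2\theta_{\rm hi}-1),\quad c_2=-u_{\rm lo}-k\sinh2\theta_{\rm hi}.$$

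All terms containing $\theta_{\rm hi}$ are $O(1)$ in $L^\infty$.

**The estimate for one node.** Fix $\chi\in C_c^\infty(-1,1)$ with $\sum_j\chi(\cdot-j)=1$. For periodic $f$, define

$$[f]_r=\sup_y\big\|\mathcal F\big(\chi\, f(y+\cdot/h)\big)\big\|_{L^r(\mathbb R)}.$$

The inequalities of Young, Hausdorff–Young and Hölder give

$$[fg]_r\lesssim[f]_r[g]_1,\qquad [f]_r\lesssim\|f\|_\infty\lesssim[f]_1,\qquad\Big|\int_{\mathbb T}f\Big|\lesssim[f]_r.$$

Let $\mathcal R=(\partial_x+2k)^{-1}$. We claim that

$$[\mathcal Rf]_1\lesssim h^{-1}[f]_r. \tag{10}$$

After rescaling, $h\mathcal R$ is convolution with $1_{x>0}e^{-2kx/h}$. Split this kernel using $\chi(x-j)$, $j\ge0$. Since $\operatorname{Re}k>h$, one integration by parts bounds the Fourier transform of the $j$th piece by $Ce^{-2j}\langle\tau+2\operatorname{Im}k/h\rangle^{-1}$. Its $L^{r'}$ norm is $O(e^{-2j})$, uniformly in $\operatorname{Im}k$. For each $j$, only boundedly many windows of $f$ contribute to a given output window. Hölder's inequality proves (10).

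Next, the Fourier transform of $\chi\,u_{\rm lo}(y+\cdot/h)$ is $O(h^{1-\gamma}\langle h\tau\rangle^\alpha)$ by the definition of $X^{\alpha,\gamma}$. For $|\tau|\ge2\Lambda$ it is $O(\Lambda^{1+\alpha}|\tau|^{-3})$, by the frequency support of $u_{\rm lo}$. Hence

$$\varepsilon:=h^{-1}\max_i[c_i]_r\lesssim h^{\alpha-\gamma}\Lambda^{\alpha+1/r}\le A^{\alpha-\gamma}.$$

**Summation over trees.** Consider finite ordered rooted trees in which each node has at most two children. If the root of $\mathcal T$ has subtrees $\mathcal T_1,\dots,\mathcal T_i$, where $i\in\{0,1,2\}$, define

$$m_{\mathcal T}=\mathcal R(c_i\,m_{\mathcal T_1}\cdots m_{\mathcal T_i}).$$

By induction, $[m_{\mathcal T}]_1\le(C\varepsilon)^{|\mathcal T|}$. There are at most $3^n$ trees with $n$ nodes. So for large $A$, the series $m=\sum_{\mathcal T}m_{\mathcal T}$ converges uniformly to a periodic solution of (9), with $[m]_1\lesssim\varepsilon$.

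Define $p$ by $-ip=k-\int_{\mathbb T}(\frac12c_1+c_2m)$. Then $e^{-ip}$ is a Floquet multiplier, so $\Delta=\cos p$. Also $|p-\lambda|\le C\varepsilon h\le h/2$ for large $A$.

Each term of the series is continuous in $\lambda$, so $p$ is continuous. Since $\cos p=\Delta$ and $\operatorname{Im}p>0$, it is holomorphic. Finally, let $k$ be real. Then $c_1$ is real, and $c_0,c_2,m$ are either all real or all imaginary. So $p$ is imaginary. ∎

## 4. Uniform bounds on $\mathcal B_A$

Let $u\in\mathcal B_A$ and $k=\kappa\ge\rho_0$. Consider the Floquet solution of (2) with multiplier $e^{L(i\kappa)}$. In the real case we may take $f,g>0$, by the Perron–Frobenius theorem. In the imaginary case we may take $g=\bar f$, because $(f,g)\mapsto(\bar g,\bar f)$ preserves (2).

Write $f=e^{\phi+w}$ and $g=e^{\phi-w}$, where $\phi$ is real and $w=w_\kappa$ is real or imaginary according to the case. The expansion of $m_+$ shows that $f/g\to1$ uniformly as $\kappa\to\infty$. Choose the branch of $w_\kappa$ that is continuous in $(x,\kappa)$ and tends to zero. It is periodic in $x$.

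Set $\vartheta_\kappa=\theta-w_\kappa$. Then

$$\vartheta_\kappa'=\kappa\sinh2w_\kappa,\qquad\phi'=\kappa\cosh2w_\kappa,\qquad Y=e^\phi(e^{-\vartheta_\kappa},-ie^{\vartheta_\kappa}). \tag{11}$$

Since $L(i\kappa)=\kappa\int\cosh2w_\kappa$, (6) gives

$$\|\sinh w_\kappa\|_2^2\lesssim\kappa^{\eta-1}. \tag{12}$$

**Lemma 4.** For $u\in\mathcal B_A$ and $\kappa\ge\rho_0$,

$$\|w_\kappa\|_2\lesssim\kappa^{3\eta-1/2},\qquad\|\vartheta_\kappa\|_\infty\lesssim\kappa^\beta,\qquad\|\vartheta_\kappa\|_2+\int_{\mathbb T}e^{2|\operatorname{Re}\theta|}\lesssim1.$$

Moreover, $\mathcal B_A$ is bounded in $H^s$ for every $s<-\frac12-3\eta$.

*Proof.* In the real case, the first bound follows from (12).

In the imaginary case write $w_\kappa=i\omega_\kappa$. For $\kappa'\in[\kappa,2\kappa]$, let $d=\omega_{\kappa'}-\omega_\kappa$. By (11),

$$|d_x|\le3\kappa,\qquad |d_x+\kappa'\sin2d|\le6\kappa|\sin\omega_\kappa|.$$

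Completing the square gives $(\sin^2d)_x\le9\kappa\sin^2\omega_\kappa$. By (12), $\int\sin^2d\le l/4$ for some $l=C\kappa^{\eta-1}<1$ independent of $\kappa'$. So each interval of length $l$ contains a point where $\sin^2d\le1/4$, and

$$\sin^2d(x)\le\frac14+9\kappa\int_{x-l}^x\sin^2\omega_\kappa.$$

Let $Z\subset\mathbb T$ be the set where the last term exceeds $1/4$. It does not depend on $\kappa'$, and $|Z|\lesssim\kappa^{2\eta-1}$ by Markov's inequality. Off $Z$, continuity in $\kappa'$ forces $|d|\le\pi/4$. Everywhere, $|d|\lesssim1+\kappa|Z|\lesssim\kappa^{2\eta}$. Thus $\|\omega_{2\kappa}-\omega_\kappa\|_2^2\lesssim\kappa^{6\eta-1}$, and dyadic summation gives the first bound.

In both cases, $|\sinh2w|\le2|\sinh w|+2|\sinh w|^2$. Hence $\|\vartheta_\kappa'\|_1\lesssim\kappa^{(1+\eta)/2}$. The mean of $\vartheta_\kappa$ is $-\int w_\kappa=O(1)$, so the second bound follows. The third follows from (12) and $\theta=w_{\rho_0}+\vartheta_{\rho_0}$.

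Finally, let $P_N$ be a Littlewood–Paley projection, with $N\ge\rho_0$. By (11), (12) and Bernstein's inequality,

$$\|P_N\theta\|_2\lesssim\|w_N\|_2+N^{(\eta-1)/2}+N^{1/2}N^{\eta-1}\lesssim N^{3\eta-1/2}.$$

This gives the Sobolev bound. ∎

By Lemma 4 and Gronwall's inequality, $T(x,y;\lambda)$ is bounded on compact sets, uniformly over $\mathcal B_A$.

**Lemma 5.** In the real case:

1. $\log\|T(x,y;\lambda)\|\le|x-y||\lambda|+C\langle\lambda\rangle^\beta$ for $|x-y|\le1$.
2. $M_{12}/\Delta$ and $-M_{21}/\Delta$ are Herglotz functions whose values at $i$ are $O(1)$.
3. $\log\|M(x;a)\|\lesssim\langle a\rangle^\eta$ for real $a$.

*Proof.* (1) We may assume $x\ge y$. Take $\kappa=\max(|\lambda|,\rho_0)$. By the Dyson series, $T$ is dominated entrywise by the transfer matrix of the system with off-diagonal entries $\kappa e^{\mp2\theta}$. That system has the positive solution $e^\phi(e^{-\vartheta_\kappa},e^{\vartheta_\kappa})$. Now use Lemma 4 and

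$$\phi(x)-\phi(y)\le\kappa(x-y)+L(i\kappa)-\kappa.$$

(2) Apply (5) to the columns of $M$ and $M^{-1}$. For $\operatorname{Im}\lambda>0$, it shows that each $M_{jj}/M_{12}$ has negative imaginary part and each $M_{jj}/M_{21}$ has positive imaginary part. Sum over $j$ and invert. The bound at $i$ follows from $\Delta(i)\ge1$.

(3) By (2), $|M_{12}|+|M_{21}|\lesssim|\Delta|\langle\lambda\rangle^2/|\operatorname{Im}\lambda|$. Since $\det M=1$, we have $\|M\|\lesssim1+|\Delta|+|M_{12}|+|M_{21}|$. Use (7) and the submean inequality for $\log\|M\|$ on the unit circle about $a$. ∎

We also need an elementary identity. Let $K,M\in SL_2(\mathbb R)$ with $|\operatorname{tr}M|<2$, and let $\Pi$ be an eigenprojection of $M$. Then

$$\|K\Pi\|^2=\|\Pi\|\,\|K\Pi K^{-1}\|. \tag{13}$$

This follows from the formula $\Pi=\psi\det(\cdot,\bar\psi)/\det(\psi,\bar\psi)$, where $\psi$ is the eigenvector.

## 5. A uniform version of (8)

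Throughout this section, $u\in\mathcal B_A$ and $\lambda=a+ib$.

**Lemma 6.**

1. Let $v$ be subharmonic near the square $|a-a_0|\le\rho$, $|b|\le\rho$. Suppose $v\le1$ on the square and $v\le0$ on its intersection with $E$. Then $v(a_0+ib)\le2L^*(a_0+ib)/\rho$.
2. Let $0\le v\le1$ be subharmonic for $|\lambda|>\rho\ge1$ and vanish on $E$. Then $v\lesssim(\rho/|\lambda|)^{1-\eta}$.

*Proof.* The function $\operatorname{Re}(\lambda-a_0)^2/\rho^2+2L^*/\rho$ is harmonic off $E$ and nonnegative on $E$. Since $L^*\ge|b|$, it is at least $1$ on the boundary of the square. The maximum principle gives (1).

For (2), part (1) and (7) give the required bound on the real axis. In each half-plane minus the disc, compare $v$ with a multiple of $\operatorname{Re}(\mp i\lambda/\rho)^{\eta-1}$. ∎

Let $\Gamma(\lambda_0,\cdot)$ be the Green function of $\mathbb C\setminus E$, extended by zero outside the component of $\lambda_0$. Comparison with the complement of one interval of $E$ gives

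$$\Gamma(\lambda_0,\lambda)\le\log^+|\lambda-\lambda_0|^{-1}+C_u\log(2+|\lambda_0|). \tag{14}$$

For $\lambda_0\in\mathcal S$ we have the uniform bound

$$\Gamma(\lambda_0,\lambda)\lesssim\Big(\frac{|\lambda_0|}{|\lambda_0|+|\lambda|}\Big)^{1-\eta}\quad\text{if }|\lambda-\lambda_0|\ge\frac{|\lambda_0|}{16}. \tag{15}$$

Indeed, let $B=\sup_{\mathbb R}\Gamma(\lambda_0,\cdot)$, which is finite by (14). The maximum principle gives $\Gamma\le B+\log^+|(\lambda-\bar\lambda_0)/(\lambda-\lambda_0)|$. Lemma 6(1), on squares of half-side $(|\lambda_0|+|a_0|)/40$, then gives $B\lesssim(B+1)|\lambda_0|^{\eta-1}$. So $B\le1$ if $\rho_0$ is large, and Lemma 6(2) gives (15).

Let $\Sigma$ be the Riemann surface of $z+z^{-1}=2\Delta(\lambda)$ over $\mathbb C\setminus E$. It is a two-sheeted branched cover, possibly disconnected. Call a function on $\Sigma$ *symmetric* if it is odd under $z\mapsto z^{-1}$ and even under $(\lambda,z)\mapsto(\bar\lambda,\bar z)$. The function $\ell=\log|z|$ is symmetric and harmonic, and $|\ell|=L$.

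If $g$ is symmetric, harmonic and tends to zero over $E$, then $|g|$ is a subharmonic function of $\lambda$ that vanishes on $E$. So Lemma 6 applies to $|g|$.

**Lemma 7.** There is a symmetric harmonic function $q$ on $\Sigma$ that tends to zero at each point over $E$, satisfies $|q|\le C_u\langle\lambda\rangle^3$, and obeys

$$q=\pm\operatorname{Im}p^3+O(|\lambda|^\beta)$$

on the sheet $\ell=\pm L$ over $\mathcal S_+$.

*Proof.* **Step 1: an approximate solution.** On $\Omega$, write $p=p_1+ip_2$. Then $\operatorname{Im}p^3=L(3p_1^2-p_2^2)$.

Choose a smooth function $W$ on $\mathbb C$, even in $b$, that equals $3p_1^2-p_2^2$ for $b\ge3h$ and $3a^2-b^2$ for $|b|\le2h$. In between, interpolate with a fixed cutoff in $|b|/h$. By (6) and Cauchy's estimates, on $|b|\le Ch$ the first derivatives of $W$ are $O(\langle\lambda\rangle)$ and the second derivatives are $O(\langle\lambda\rangle/h)$.

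The Laplacian of $\ell W$ in the variable $\lambda$ is

$$\nu=2\nabla\ell\cdot\nabla W+\ell\,\nabla^2W.$$

It is symmetric and supported over $|b|\le3h$.

Let $a_j=j|j|$ for $j\in\mathbb Z$, and let $\chi_j(a)$ be the piecewise linear partition of unity with these nodes. Given $N\ge\max(\rho_0,j^2)$, choose $b_1\asymp N^\eta$ with $b_1\ge4h$ on $|\lambda|\le2N$. Then $\chi_j\nu$ is supported over the rectangle

$$Q_j=[a_{j-1},a_{j+1}]\times[-b_1,b_1].$$

Apply Caccioppoli's inequality to $L$ on discs of radius $N^\eta$ and use (7). This gives $\int_{Q_j}|\nabla L|^2\lesssim N^{1/2+\eta}$. Consequently

$$\int_{Q_j}|\nu|^2\lesssim N^{5/2+\eta},\qquad\int_{Q_j}|\nu|\lesssim N^{3/2+\eta}. \tag{16}$$

Here and below, integrals use area measure in $\lambda$.

**Step 2: cancellation.** Let $g$ be symmetric and harmonic over $|\lambda-a_j|<N/20$, tend to zero over $E$, and satisfy $|g|\le1$. We claim that

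$$\Big|\int_\Sigma g\chi_j\nu\Big|\lesssim N^{3\eta}. \tag{17}$$

Lemma 6(1) gives $|g|\lesssim(|b|+N^\eta)/N$ on $|\lambda-a_j|\le N/100$.

Consider the sheet $\ell=L$ over the upper half-disc with center $a_j+ib_1$ and radius $N/200$. On its diameter, $g=O(N^{\eta-1})$. Subtract a harmonic function of this size with the same values on the diameter, and apply Schwarz reflection. This gives

$$g=c(b-b_1)+O\big(N^{\eta-1}+N^{-2}|\lambda-a_j-ib_1|^2\big),\qquad|c|\lesssim N^{-1}.$$

By (6) and symmetry, it follows that $|g-c\ell|\lesssim N^{\eta-1}$ over $|\lambda-a_j|\le10\sqrt N$. (Where $|b|\le b_1$, each of the two terms already has this size.)

Apply Lemma 6(1) again, now to $|g-c\ell|$ on squares of half-side $\sqrt N$. We obtain $|g-c\ell|\lesssim N^{2\eta-3/2}$ over $Q_j$. By (16), the contribution of $g-c\ell$ to (17) is $O(N^{3\eta})$.

For the remaining term, note that $\ell\nu=\operatorname{div}(L^2\nabla W)$. On the top edge of $Q_j$, the Cauchy–Riemann equations give

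$$L^2W_b=-\partial_a(2p_1p_2^3).$$

Integrating by parts in $Q_j$, and then along its horizontal edges, yields

$$\int_{Q_j}\chi_j\operatorname{div}(L^2\nabla W)=-\int_{Q_j}\chi_j'L^2W_a+4\int\chi_j'(a)\,(p_1p_2^3)(a+ib_1)\,da.$$

Since $\int|\chi_j'|=2$, this is $O(N^{1+3\eta})$. Multiplying by $c$ proves (17).

**Step 3: the correction.** Let $\Gamma_\Sigma$ be the Green function of $\Sigma$. By Lindelöf's principle, it is bounded by the pullback of $\Gamma$. For a point $\zeta$ over $\lambda_0$, put

$$q_j(\zeta)=\frac1{2\pi}\int_\Sigma\Gamma_\Sigma(\zeta,\cdot)\,\chi_j\nu.$$

This function is symmetric and has Laplacian $-\chi_j\nu$. It tends to zero over $E$, by (14), (16) and the regularity of $E$.

Since $\nu$ is symmetric, we may replace $\Gamma_\Sigma(\zeta,\cdot)$ in this integral by its symmetric part $g$. This satisfies $|g(\lambda)|\le\Gamma(\lambda_0,\lambda)+\Gamma(\lambda_0,\bar\lambda)$.

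Suppose $\lambda_0\in\mathcal S$ and put $\rho=|\lambda_0|$. Use (15), and (17) with $N=\rho+j^2$. Because $\eta<1/8$,

$$\sum_j|q_j(\zeta)|\lesssim\rho^{1-\eta}\sum_j(\rho+j^2)^{4\eta-1}\lesssim\rho^\beta.$$

For arbitrary $\lambda_0$, put $\rho=\rho_0+|\lambda_0|$. By (14) and Lemma 6(2), the terms with $j^2\ge10\rho$ obey the same bounds with an extra factor $C_u\log\rho$. By (14), (16) and Cauchy–Schwarz, the remaining terms sum to $O_u(\rho^3)$.

So the series converges uniformly over bounded sets, and $q=\ell W+\sum_jq_j$ has the required properties. ∎

**Proposition 8.** Uniformly in $x$ and $u\in\mathcal B_A$,

$$\log\|F\Pi_\pm\|\le\pm4t\operatorname{Im}p^3+C(1+|t|)|\lambda|^\beta\quad\text{on }\mathcal S_+, \tag{18}$$

$$\log\|F\|\le C(1+|t|)\langle\lambda\rangle^3\quad\text{on }\mathbb C. \tag{19}$$

*Proof.* The function

$$v=\log\|F(M^0-z^{-1})\|-L^*-4tq$$

is subharmonic on $\Sigma$ and even under conjugation.

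As $\lambda\to a\in E$, we have $\limsup v\le C_1\langle a\rangle^\eta$. In the imaginary case this follows from unitarity. In the real case, (13) and continuity give

$$\|F(M^0-z^{-1})\|^2=\|M^0-z^{-1}\|\,\|M^t-z^{-1}\|\quad\text{on }E,$$

and Lemma 5(3) applies at both times.

Let $v_*(\lambda)$ be the maximum of $C_1\langle\lambda\rangle^\eta$ and the values of $v$ over $\lambda$. On $E$, set $v_*=C_1\langle\lambda\rangle^\eta$. Then $v_*$ is subharmonic on $\mathbb C$ and has at most cubic growth. By (8) and Lemma 7, it is $O_u(|\lambda|^\beta)$ on $\mathcal S$. So Phragmén–Lindelöf gives

$$B:=\sup_{\mathbb C}v_*/\langle\lambda\rangle^\beta<\infty.$$

We now bound $B$ uniformly. For $\rho\ge1$, apply Lemma 6(1) to $v_*-C(\rho+|a|)^\eta$ on the square of half-side $\rho+|a|$ about $a$. This gives

$$v_*(a)\lesssim(\rho^\eta+B\rho^{\beta-1})\langle a\rangle^\beta.$$

Comparison with $\operatorname{Re}(1\mp i\lambda)^\beta$ in the two half-planes yields $B\lesssim\rho^\eta+B\rho^{\beta-1}$. Choosing $\rho$ large gives $B\lesssim1$.

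Over $\mathcal S_+$ we have $M^0-z^{-1}=(z-z^{-1})\Pi_\pm$ and $\log|z-z^{-1}|=L^*+O(h)$. Together with Lemma 7, this proves (18). It also proves (19) on $\mathcal S$.

To extend (19), let $B_0=\max_{|\lambda|\le\rho_0}\log\|F\|$. In the two omitted sectors, for $|\lambda|\geq\rho_0$, Phragmén–Lindelöf gives

$$\log\|F\|\le C(1+|t|)|\operatorname{Re}\lambda^3|+2B_0\rho_0|\operatorname{Re}\lambda^{-1}|.$$

The maximum principle on $|\lambda|\le4\rho_0$ then gives $B_0\le C(1+|t|)+B_0/2$. This proves (19). ∎

## 6. Uniqueness of limits

Let $\mathcal Y$ be the Banach space $L^1\big([0,2]^2;C(\{|\lambda|\le1\};\mathbb C^{2\times2})\big)$. For a potential $u$ with continuous primitive, let $\iota u\in\mathcal Y$ be its transfer matrix $T$.

**Proposition 9.** Let $u_j,\tilde u_j\in\mathcal B_A$ satisfy $\iota u_j-\iota\tilde u_j\to0$ in $\mathcal Y$, and let $t_j,\tilde t_j\to t$. Then

$$\iota S_{t_j}u_j-\iota S_{\tilde t_j}\tilde u_j\to0\ \text{ in }\mathcal Y,\qquad S_{t_j}u_j-S_{\tilde t_j}\tilde u_j\to0\ \text{ in }H^s$$

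for every $s<-\frac12-3\eta$.

*Proof.* It suffices to prove this along a subsequence.

**Step 1: an entire intertwining matrix.** For bounded $x$ and $\lambda$, we have $\|\partial_xT(x,0)\|\le Ce^{2|\operatorname{Re}\theta(x)|}$. The right side is bounded in $L^1(\mathbb T)$ by Lemma 4. By the theorems of Helly and Montel, we may therefore assume that the initial and final transfer matrices of both sequences converge for all $x,y$, locally uniformly in $\lambda$. The limits are continuous at all points of $\mathcal C^2$, where $\mathcal C\subset\mathbb R$ is periodic and has countable complement.

The two initial limits agree almost everywhere, and hence on $\mathcal C^2$. So the two sequences have the same limiting $\Delta$, $p$ and $\Pi_\pm(x)$, for $x\in\mathcal C$. Denote the final limits by $T,\tilde T$, and their monodromy matrices by $M,\tilde M$.

By (19) and (4), we may also assume that the time-evolution matrices converge for every $x$, to $F(x)$ and $\tilde F(x)$. Put $G=\tilde FF^{-1}$. Then $G$ is periodic in $x$, and

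$$\tilde T(x,y)G(y)=G(x)T(x,y)\qquad(x,y\in\mathcal C). \tag{20}$$

On $\mathcal S_+$, write $G=\sum_\pm(\tilde F\Pi_\pm)(\Pi_\pm F^{-1})$. The matrix $\Pi_\pm F^{-1}$ is the adjugate of $F\Pi_\mp$, so it has the same norm. The cubic terms in (18) therefore cancel, and $\log\|G\|\le C_t|\lambda|^\beta$ on $\mathcal S$. By (19) and Phragmén–Lindelöf,

$$\log\|G(x;\lambda)\|\le C_t\langle\lambda\rangle^\beta\qquad(\lambda\in\mathbb C,\ x\in\mathcal C). \tag{21}$$

The symmetry $\lambda\mapsto-\lambda$ and (20) at $\lambda=0$ show that $G(x;0)=G_0=\operatorname{diag}(g_0,g_0^{-1})$, independently of $x\in\mathcal C$.

**Step 2: $G(x;\lambda)=G_0$ for almost every $x$.** In the imaginary case, $G$ is unitary on $\mathbb R$ and has order less than one. Hence it is constant.

Consider the real case. The conclusions of Lemma 5 pass to the limit, and so does the inequality $|\Delta|\ge\sinh|\operatorname{Im}\lambda|$. Thus the zeros $\lambda_n$ of $\Delta$ are real and simple. At these zeros $-M_{12}M_{21}=1+M_{11}^2$, so $\|M\|\lesssim|M_{12}|+|M_{21}|$. The Herglotz representation then gives

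$$\sum_n\frac{\|M(y;\lambda_n)\|+\|\tilde M(x;\lambda_n)\|}{|\Delta'(\lambda_n)|\langle\lambda_n\rangle^2}\lesssim1.$$

Fix $x,y\in\mathcal C$ with $|x-y|<1$, and put $K=G(x)T(x,y)$. By (20), $KM(y)K^{-1}=\tilde M(x)$. At $\lambda_n$ the eigenprojections of $M(y)$ are $(1\mp iM(y))/2$, so (13) gives $\|K\|\le\|M(y)\|+\|\tilde M(x)\|$ there. Therefore the series

$$J(\lambda)=\sum_n\frac{K(\lambda_n)}{\Delta'(\lambda_n)}\Big(\frac1{\lambda-\lambda_n}+\frac{\lambda_n}{1+\lambda_n^2}\Big)$$

converges, and $\|J\|\lesssim\langle\lambda\rangle^2/|\operatorname{Im}\lambda|$ uniformly in $x,y$.

The function $K/\Delta-J$ is entire and bounded by $e^{C_t\langle\lambda\rangle}/|\operatorname{Im}\lambda|$. The submean inequality for its logarithm shows that it has exponential type.

By (21) and Lemma 5(1), $K/\Delta\to0$ along every ray with $|\operatorname{Im}\lambda|>|x-y||\lambda|$. Four such rays divide the plane into sectors of opening less than $\pi$. So Phragmén–Lindelöf shows that $K/\Delta-J$ is a polynomial of degree at most one. Its values at $\pm i$ are bounded uniformly in $y$. Consequently

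$$\|G(x;i\kappa)T(x,y;i\kappa)\|\le C_t|\kappa|\,|\Delta(i\kappa)|\qquad(|\kappa|\ge1).$$

Let $y\to x-1$ and $y\to x+1$ within $\mathcal C$. The two limits of $T(x,y)$ are $M(x)$ and $M(x)^{-1}$, whose sum is $2\Delta$. Hence $\|G(x;i\kappa)\|\le C_t|\kappa|$. By (21), $G$ is a polynomial of degree at most one. Its symmetry and determinant give

$$G(x;\lambda)=\begin{pmatrix}g_0&g_1\lambda\\g_2\lambda&g_0^{-1}\end{pmatrix},\qquad g_1(x)g_2(x)=0.$$

By (11) and convergence of eigenprojections, the functions $\vartheta_\kappa$ of the final potentials converge pointwise. Call the limits $\vartheta_\kappa$ and $\tilde\vartheta_\kappa$. By Lemma 4 and Fatou's lemma, for almost every $x$ both stay bounded along some common sequence $\kappa\to\infty$. Since $G$ maps eigenvectors to eigenvectors,

$$e^{-2\tilde\vartheta_\kappa}=\frac{g_0e^{-2\vartheta_\kappa}+g_1\kappa}{g_0^{-1}-g_2\kappa e^{-2\vartheta_\kappa}}.$$

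Along that sequence, the right side is unbounded if $g_1\ne0$ and tends to zero if $g_2\ne0$. Both are impossible, so $G=G_0$.

**Step 3: normalization.** In both cases we now have $\tilde T=G_0TG_0^{-1}$ almost everywhere.

Fix $\kappa$, and let $d_j=\tilde\vartheta_{\kappa,j}-\vartheta_{\kappa,j}$, computed for the final potentials. By (11), $e^{-2d_j}\to g_0^2$ almost everywhere. The $d_j$ are uniformly bounded, and in the imaginary case they are uniformly Lipschitz. So in either case they are precompact in $L^2$, and each limit point is a constant $c$ with $e^{-2c}=g_0^2$.

The primitives have mean zero, so Lemma 4 gives $|c|\lesssim\kappa^{3\eta-1/2}$. The final primitives therefore satisfy

$$\limsup_j\|\tilde\theta_j-\theta_j\|_2\lesssim\kappa^{3\eta-1/2}.$$

Let $\kappa\to\infty$. We obtain $g_0^2=1$, so $\tilde T=T$ almost everywhere. Dominated convergence gives the first assertion. We also obtain the second assertion in $H^{-1}$, and interpolation with the Sobolev bound of Lemma 4 completes the proof. ∎

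## 7. Proofs of the theorems

### Proof of Theorem 2

The hypotheses give

$$\frac{\alpha}{\gamma(\gamma-\alpha)}\le\frac{10\alpha}{9\gamma^2}<\frac19.$$

So we may choose $\eta<1/8$ as in Proposition 3, with $s<-\frac12-3\eta$.

Let $\mathcal K_A$ be the closure of $\iota\mathcal B_A$ in $\mathcal Y$. By Proposition 9, the maps $(t,\iota u)\mapsto\iota S_tu$ and $\iota u\mapsto u$ are uniformly continuous for bounded $t$. They therefore extend to continuous maps

$$\widehat S:\mathbb R\times\mathcal K_A\to\mathcal K_A,\qquad\pi:\mathcal K_A\to H^s.$$

The extensions are consistent as $A$ increases, and $\widehat S_t$ is a group.

On a closed ball of $X^{\alpha,\gamma}$, convergence in distributions is equivalent to uniform convergence of primitives. In this topology the ball is compact and $\iota$ is continuous. Smooth elements are dense in the ball, because convolution with a probability kernel does not increase the norm.

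By Proposition 3, $\iota$ therefore maps the ball into some $\mathcal K_A$, and $\pi\iota$ is the identity on it. The map

$$\Phi_t=\pi\widehat S_t\iota$$

has the stated properties. Uniqueness follows from density. ∎

### Proof of Theorem 1

**Convergence.** Let $\alpha>0$ and $0<\gamma<1/2$. For $n\in\mathbb Z$, the process $x\mapsto\int_0^xe^{-iny}\xi(y)\,dy$ has Gaussian increments, of variance at most $\varsigma|I|$ over intervals with $|I|\le1$. By Kolmogorov's criterion, every moment of its $C^\gamma[0,2]$ norm is bounded uniformly in $n$. By Borel–Cantelli, these norms are almost surely $O(\langle n\rangle^\alpha)$. Integration by parts against $e^{-i(\tau-n)x}$ handles noninteger $\tau$. So $\xi\in X^{\alpha,\gamma}$ almost surely, for all such $\alpha,\gamma$.

Convolutions with kernels bounded in $L^1$ are uniformly bounded on $X^{\alpha,\gamma}$.

For the sharp truncation $\xi_N$, put $B=2\langle\tau\rangle/|I|$. If $N\le B^{2/\gamma}$, the Dirichlet kernel costs only a factor $O(\log B)$ in the bound for $\int_Ie^{-i\tau x}\xi_N$. Otherwise,

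$$\Big|\int_Ie^{-i\tau x}(\xi-\xi_N)\Big|\lesssim\langle\tau\rangle N^{-\gamma}\log N\,\|\xi\|_{X^{\alpha,\gamma}}\lesssim|I|\,\|\xi\|_{X^{\alpha,\gamma}}.$$

So $\xi_N$ is bounded in $X^{\alpha',\gamma'}$ whenever $\alpha'>\alpha$ and $\gamma'<\gamma$.

Part 1 now follows from Theorem 2, by taking $\alpha$ and $\alpha'$ arbitrarily small.

**Invariance.** Let $\mathbb W_\epsilon$ be the law of $\xi_\epsilon=(1-\epsilon^2\partial_x^2)^{-1/2}\xi$. Define the Gibbs probability measure

$$d\mathbb G_\epsilon=Z_\epsilon^{-1}\,1_{\{\int u^2\le\varsigma/\epsilon\}}\exp\Big(-\frac{\sigma\epsilon^2}{2\varsigma}\int u^4\Big)\,d\mathbb W_\epsilon.$$

We use two published results.

- **Invariance of the Gibbs measure** ([B]; see also [OQV, §§1.2–1.4]). The mKdV flow preserves $\mathbb G_\epsilon$. This flow is almost surely the $L^2$ limit of classical solutions with mollified data.
- **The exponential estimate** [OQV, §1.1]. For each $c>0$, the integral $\int1_{\{\int u^2\le\varsigma/\epsilon\}}\exp(c\epsilon^2\int u^4)\,d\mathbb W_\epsilon$ stays bounded as $\epsilon\to0$. It is stated there for $\varsigma=1$, and the general case follows by scaling $u$.

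The flows of mKdV and (1) differ by a translation that depends only on $t$ and $\int u^2$. Such a map preserves every translation-invariant measure on $L^2$. Also, $L^2$ convergence implies uniform convergence of primitives. So the first result shows that $\widehat S_t$ preserves $\iota_*\mathbb G_\epsilon$.

The covariance of $\sqrt\epsilon\,\xi_\epsilon$ is $\frac\varsigma2\sum_ne^{-|x+n|/\epsilon}-\epsilon\varsigma$. Wick's formula therefore gives

$$\epsilon\int\xi_\epsilon^2\to\frac\varsigma2,\qquad\epsilon^2\int\xi_\epsilon^4\to\frac{3\varsigma^2}4$$

in probability. The exponential estimate supplies uniform integrability of the densities. Hence $\|\mathbb G_\epsilon-\mathbb W_\epsilon\|_{TV}\to0$. For every bounded continuous $f$ on $\mathcal Y$, it follows that

$$\mathbb Ef(\widehat S_t\iota\xi_\epsilon)-\mathbb Ef(\iota\xi_\epsilon)\to0.$$

The operator $(1-\epsilon^2\partial_x^2)^{-1/2}$ is convolution with a probability kernel. So almost surely $\iota\xi_\epsilon\to\iota\xi$ within a single set $\mathcal K_A$, with $A$ random. By dominated convergence, $\widehat S_t\iota\xi$ has the law of $\iota\xi$. Applying $\pi$ proves part 2.

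**The group property.** By this equality of laws, $\widehat S_t\iota\xi$ almost surely belongs to the $\sigma$-compact set $\iota X^{\alpha,\gamma}$. It therefore equals $\iota\Phi_t\xi$, and

$$\Phi_{t'}\Phi_t\xi=\pi\widehat S_{t'}\widehat S_t\iota\xi=\Phi_{t+t'}\xi.$$

This proves part 3. ∎

## References

[Bd] M. Benedicks, *Positive harmonic functions vanishing on the boundary of certain domains in $\mathbb R^n$*, Ark. Mat. 18 (1980).

[Bn] C. Bennewitz, *A proof of the local Borg–Marchenko theorem*, Comm. Math. Phys. 218 (2001).

[B] J. Bourgain, *Periodic nonlinear Schrödinger equation and invariant measures*, Comm. Math. Phys. 166 (1994).

[Ch] A. Chapouto, *A refined well-posedness result for the modified KdV equation in the Fourier–Lebesgue spaces*, arXiv:2006.15671.

[C] M. Christ, *Power series solution of a nonlinear Schrödinger equation*, Ann. of Math. Stud. 163 (2007).

[D] A. Deya, *Cubic NLS on the circle with white-noise initial data: a strong solution*, arXiv:2612.12903.

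[F] J. Forlano, *A remark on the well-posedness of the modified KdV equation in $L^2$*, arXiv:2205.13110.

[HO] I. Hur, D. C. Ong, *Restrictions on the existence of a canonical system flow hierarchy*, arXiv:1811.11366.

[KM] T. Kappeler, J.-C. Molnar, *On the wellposedness of the defocusing mKdV equation below $L^2$*, arXiv:1606.07052.

[KT] T. Kappeler, P. Topalov, *Global well-posedness of mKdV in $L^2(\mathbb T,\mathbb R)$*, Comm. Partial Differential Equations 30 (2005).

[KVZ] R. Killip, M. Vişan, X. Zhang, *Low regularity conservation laws for integrable PDE*, Geom. Funct. Anal. 28 (2018).

[KoT] H. Koch, D. Tataru, *Conserved energies for the cubic NLS in 1-d*, arXiv:1607.02534.

[N] T. Nguyen, *Power series solution of the modified KdV equation*, arXiv preprint, November 2007.

[OQV] T. Oh, J. Quastel, B. Valkó, *Interpolation of Gibbs measures with white noise for Hamiltonian PDE*, J. Math. Pures Appl. 97 (2012), arXiv:1005.3957.

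[OTW] T. Oh, N. Tzvetkov, Y. Wang, *Solving the 4NLS with white noise initial data*, arXiv:1902.06169.

[QV] J. Quastel, B. Valkó, *KdV preserves white noise*, Comm. Math. Phys. 277 (2008).
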